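# Long Necks, SO(3)-instantons and the Atiyah–Floer Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** A short proof is given of the theorem of Daemi, Fukaya and Lipyanskiy on the Atiyah–Floer conjecture for admissible bundles. It shows that the two Floer complexes coincide for a suitable long neck.

**Contents.** 1 Introduction · 2 Floer homology groups · 3 Proof of the Main Theorem · 4 Linear analysis · 5 Non-linear analysis · 6 Perturbations

## 1 Introduction

Atiyah predicted that when a 3-manifold is stretched along a surface, instantons turn into holomorphic strips in the moduli space of flat connections on that surface [Ati88]. For admissible SO(3)-bundles, Daemi, Fukaya and Lipyanskiy obtained the predicted isomorphism of Floer groups by another route [DFL21a]. They count solutions of Lipyanskiy's *mixed equation*, whose analysis fills the companion paper [DFL21b] and much of [DFL21a]. Here we prove their theorem by stretching the neck, using only the two equations that define the Floer groups.

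### Main Results

Let $Y$, $Y'$ be compact connected oriented 3-manifolds with the same oriented boundary $\Sigma$, which has two components. Let $E$, $E'$ be SO(3)-bundles on them, restricting to one bundle $F$ that is non-trivial on both components of $\Sigma$. These data are an *admissible splitting* of the glued pair $(Y_\#,E_\#)$, whose relatively $\mathbb Z/4$-graded instanton homology is denoted by $\mathrm I_*(Y_\#,E_\#)$. Let $M$ be the moduli space of flat connections on $F$. The perturbed flat connections on $E$ and $E'$ define Lagrangians $L$ and $L'$ in $M$.

**Theorem 1** ([DFL21a]). *Suppose that $L$ and $L'$ are embedded. Then $(L,L')$ is a monotone pair with Maslov numbers in $4\mathbb Z$. Its strips have a coherent system of orientations for which the Lagrangian Floer homology $\mathrm{SI}_*(Y_\#,E_\#)$ is isomorphic to $\mathrm I_*(Y_\#,E_\#)$ as a relatively $\mathbb Z/4$-graded abelian group.*

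As in [DFL21a], the coherent system is constructed in the proof, by transport from the gauge side; see Remark 3.4. We deduce the theorem from a statement about moduli spaces. Let $Y_T$ be $Y_\#$ with a neck $[0,T]\times\Sigma$ inserted.

**Theorem 2.** *With the perturbations of Subsection 2.3, the following holds for all large integers $T$. Every non-constant instanton on $\mathbb R\times Y_T$ has positive index. Those of index one are regular and, modulo translation, correspond bijectively to the Floer strips of index one with the same limits.*

Section 3 reduces both theorems to three propositions, which are proved in Sections 4 and 5. Three observations keep the analysis short.

1. We write a connection as the lift of a map to $M$ plus a remainder, and we smooth the map at the scale of $\Sigma$. The failure of $L^2_1\subset C^0$ on the strip then costs only a factor $T^{1/4}$, while the lift of a Floer strip is an instanton up to an error $T^{-1/2}$. So $L^2$ estimates suffice for gluing.
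2. The uniform linear estimate, including its part over $Y$ and $Y'$, comes from differentiating the topological energy twice.
3. Where its curvature is small, an instanton is close to the lift of a map with exact Lagrangian boundary values. Compactness then follows from the isoperimetric inequality in $M$.

We use the standard foundations of the two Floer theories and Herald's construction of $L$ and $L'$ [Her94]. From [DFL21a, DFL21b] we need only definitions. No new boundary value problem has to be studied, there are no Morse–Bott ends, and no bubble is ever constructed.

Dostoglou and Salamon carried out the adiabatic limit for mapping tori [DS94]. The division into existence, uniqueness and compactness is theirs, as is the Hamiltonian perturbation on the neck. Programs for general splittings appear in [Sal95, LL95, Dun13]. The closest to ours is Duncan's. For splittings into elementary cobordisms he proves a compactness theorem like Proposition 3.2 [Dun12] and reports the equality of gradings, leaving the converse of compactness open [Dun13]. Xu obtains Lagrangian boundary values from an isoperimetric inequality for the Chern–Simons functional [Xu19].

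Excluding energy loss by monotonicity, without identifying the bubbles, is a device used by Wehrheim and Woodward [WW12]. Wuebben uses it, together with a two-step uniqueness argument like ours, in an adiabatic limit for the mixed equation [Wue26]. For constant solutions of the mixed equation, the second observation appears in [DFL21a, §4.3]. To our knowledge, the smoothed chart of Section 4 is new, as is Theorem 2 in this generality.

**Notations.** On $\mathfrak{su}(2)\cong\mathfrak{so}(3)$ we use $\langle a,b\rangle=-\operatorname{tr}(ab)$. The $L^2$ norm and pairing are $\|\cdot\|$ and $(\cdot,\cdot)$. Constants $C$, and those implicit in $O(\cdot)$, are independent of $T$ and of the position along the neck. They may depend on a strip that has been fixed.

## 2 Floer homology groups

### 2.1 3-manifolds with long necks

Fix metrics on $Y$ and $Y'$ which, near the boundary, are products with the same metric on $\Sigma$. For a large integer $T$ put $\varepsilon=1/T$ and
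$$Y_T=Y\cup([0,T]\times\Sigma)\cup -Y',\qquad Z_T=\mathbb R\times Y_T,\qquad S_T=\mathbb R\times[0,T],\qquad S=\mathbb R\times[0,1].$$
Points of $S_T$ and $S$ are written $z=(s,t)$. The projection of the *neck* $S_T\times\Sigma$ to $S_T$ extends to $Z_T$ by collapsing the *caps* $\mathbb R\times Y$ and $\mathbb R\times Y'$ to the boundary lines. Its *fibres* are copies of $\Sigma$, $Y$ and $Y'$. The preimage of $U\subset S_T$ is denoted by $Z(U)$.

A gauge transformation is an SO(3)-automorphism that lifts to SU(2) on each fibre. By Mayer–Vietoris, this enlarges the determinant one gauge group of $Y_T$ by the involution dual to a component of $\Sigma$. The enlarged group is the one that defines $\mathrm I_*$.

The space $M$ is a compact Kähler manifold. Its tangent space at $[\alpha]$ consists of the $\alpha$-harmonic 1-forms, with $J=*$ and $\Omega(c,c')=\int_\Sigma\langle c\wedge c'\rangle$.

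### 2.2 3-manifold Lagrangians

Let $h$ be a holonomy perturbation supported in the interior of $Y$. Put $\mathcal F_B=F_B+*_3\nabla h(B)$, and let $d^h_B$ be the derivative of $B\mapsto\mathcal F_B$. Call $B$ a *solution* if $\mathcal F_B=0$.

The hypothesis of Theorem 1 provides $h$ with the following property [Her94]. The solutions modulo gauge form a compact manifold with tangent spaces $\ker d_B^h/\operatorname{im}d_B$, and restriction embeds it in $M$ as the Lagrangian $L$. There is a similar $h'$ on $-Y'$. We fix any such $h,h'$ for which $L$ and $L'$ are transverse, as in the definition of $\mathrm{SI}_*$.

Let $N$ be $Y$ or $-Y'$ with a fixed collar added, or the product of $\Sigma$ with a fixed interval. In the last case there is no perturbation, and the manifold of solutions is $M$.

**Lemma 2.1.** *Let $B$ be a solution on $N$. The following hold with constants independent of $B$.*

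(i) *$\|\phi\|\le C\|d_B\phi\|$ for 0-forms on $N$, and likewise on each fibre.*

(ii) *The $L^2$ distance from a 1-form $b$ to $\ker d^h_B$ is at most $C\|d^h_Bb\|$.*

(iii) *If $m\ge2$ and $B_1$ is sufficiently $L^2_m$-close to $B$, then $\|B_1-B_2\|_{L^2_m}\le C\|\mathcal F_{B_1}\|_{L^2_{m-1}}$ for some solution $B_2$.*

*Proof.* A non-zero parallel section would reduce a flat connection on a component of $\Sigma$ to SO(2), forcing $w_2(F)$ to vanish there. This gives (i).

On the slice $\{d_B^*b=0,\ *b|_{\partial N}=0\}$, Hodge theory gives $\|b\|_{L^2_m}\le C(\|d^h_Bb\|_{L^2_{m-1}}+\|b\|)$ for $m\ge1$. So $d^h_B$ is bounded below on a complement of its kernel, which gives (ii). This kernel is the tangent space of the manifold of solutions in the slice. For (iii), move $B_1$ into the slice, write it as a solution plus an element of the complement, and apply Taylor's formula. The constants are uniform because the manifold of solutions is compact and the kernels have constant dimension. ∎

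### 2.3 The two chain complexes

A *strip* from $x$ to $y$, for $x,y\in L\cap L'$, is a smooth map $u:S\to M$ with $u(s,0)\in L$ and $u(s,1)\in L'$ that converges exponentially, with all derivatives, to $x$ and $y$ as $s\to-\infty$ and $s\to+\infty$. Reversing the orientation of $\Sigma$ and reflecting $S$ gives the opposite placement of the Lagrangians. For a Hamiltonian $H$, a *Floer strip* is a strip satisfying
$$\partial_su+J\partial_tu+\nabla H_t(u)=0.\tag{2.1}$$
For any strip put $D_u\nu=\nabla_s\nu+J\nabla_t\nu+\nabla_\nu\nabla H_t$, acting on $L^2_1$ sections with boundary values in $TL$ and $TL'$. We fix $H$ as in the next lemma, which is proved in Section 6.

**Lemma 2.2.** *There is $H$, vanishing to infinite order on $\{0,1\}\times M$ and on $[0,1]\times(L\cap L')$, such that all its chords from $L$ to $L'$ are constant and $D_u$ is onto for every Floer strip.*

The index of $D_u$ is the Maslov index $\mu(u)$. Finite energy solutions of (2.1) with these boundary conditions are Floer strips, and they satisfy $\|\partial_su\|^2=\int u^*\Omega$. We use the following standard result [Flo88b, Oh93].

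**(S)** For a monotone pair with Maslov numbers in $4\mathbb Z$, there are finitely many Floer strips of index one modulo translation. Counted with coherent orientations, they define a complex whose homology does not depend on the regular choice of almost complex structure and Hamiltonian.

We now extend $H$ to all connections $\alpha$ on $F$. The traces of the holonomies around finitely many loops, lifted to SU(2), embed $M$ in a Euclidean space. Thicken the loops to bands of parallel loops indexed by $q\in[0,1]$, and let $\tau_q(\alpha)$ be the vector of traces. Extend $H_t$ to a function $G_t$ on the Euclidean space, using a tubular retraction and a cutoff. For a bump function $\psi$ of integral one, put
$$\widehat H_t(\alpha)=\int_0^1G_t(\tau_q(\alpha))\,\psi(q)\,dq,\qquad h_T(B)=h(B|_Y)+h'(B|_{Y'})+\varepsilon\int_0^T\widehat H_{\varepsilon t}(B|_{\{t\}\times\Sigma})\,dt .$$
The last term averages an invariant function of holonomies over a two-parameter family of loops, as do the perturbations of [Flo88a, DS94]. Thus $h_T$ has the usual properties of holonomy perturbations. Its gradient is pointwise bounded and is smooth in Sobolev norms, with derivatives bounded on bounded sets, and its Hessian acts boundedly on $L^2$. The gradient on a fibre depends only on the connection on that fibre.

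For a connection $A$ on $Z_T$, put $\mathcal F_A=F_A+*_3\nabla h_T$, with the gradient taken on each slice $\{s\}\times Y_T$. Write $d_A^h$ for the derivative of $A\mapsto \mathcal F_A$. An *instanton* is a solution of $\mathcal F_A^+=0$ with $\|\mathcal F_A\|<\infty$. The *topological energy* over $U\subset S_T$ is
$$\mathcal E(A;U)=-\int_{Z(U)}\langle\mathcal F_A\wedge\mathcal F_A\rangle ,\qquad \mathcal E(A)=\mathcal E(A;S_T).$$
For an instanton it equals $\int_{Z(U)}|\mathcal F_A|^2$. After integration over the fibres, the perturbation contributes only an $s$-derivative to the integrand. So for a compact domain $U$, Stokes' theorem gives
$$\frac{d}{d\lambda}\mathcal E(A+\lambda a;U)=-2\int_{\partial Z(U)}\langle\mathcal F_{A+\lambda a}\wedge a\rangle .\tag{2.2}$$

A critical point of the perturbed Chern–Simons functional is flat on each $\{t\}\times\Sigma$, and it traces out a chord of $H$. The chord is constant, so the gradient and Hessian of $\widehat H$ vanish along it. Hence the critical points modulo gauge are the points $x\in L\cap L'$.

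They are non-degenerate. Indeed, on the neck a $d^h$-closed 1-form has a class in $T_xL\cap T_xL'=0$. It is therefore exact on the union of the neck with either of $Y$ and $Y'$, and the two primitives agree by Lemma 2.1(i).

Let $\operatorname{ind}A$ be the index of the ASD operator $(d_A^*,d_A^{h,+})$. We use two standard facts [Flo88a, BD95, Don02].

**(G1)** There are numbers $c(x)$ such that $\operatorname{ind}A=\pi^{-2}\mathcal E(A)+c(x)-c(y)$ for connections from $x$ to $y$. If $x=y$, the index lies in $4\mathbb Z$.

**(G2)** The ASD determinant lines can be coherently oriented. If all non-constant instantons have positive index and those of index one are regular, then the signed count of the latter is a differential with homology $\mathrm I_*(Y_\#,E_\#)$. (A further small perturbation makes the other moduli spaces regular without changing this count.)

The numbers $c(x)$ can be taken independent of $T$. As the length of the neck varies continuously, the critical points stay non-degenerate and their critical values stay fixed.

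## 3 Proof of the Main Theorem

### 3.1 Lifting maps to connections

The universal SO(3)-bundle over $M\times\Sigma$ has a connection that is tautological along $\Sigma$, and whose mixed curvature sends a tangent vector of $M$ to its harmonic representative [DK90, §5.2]. Over $L\times Y$ there is likewise a universal bundle with a tautological partial connection along $Y$. Solutions are flat near $\partial Y$. So we can complete this partial connection to a connection that, near $L\times\partial Y$, is pulled back from $L\times\Sigma$. Do the same for $Y'$.

By gauge invariance, at a flat connection $\alpha$ we have $*\nabla\widehat H_t=J\nabla H_t-d_\alpha\zeta_t$ for a unique 0-form $\zeta_t$.

Call a map $v$ from a domain in $S_T$ to $M$ *collared* if it sends the boundary lines to $L$ and $L'$ and is independent of $t$ within distance $\frac14$ of them. The pullbacks of the universal connections by $v$ then fit together smoothly. The *lift* $A_v$ is this pullback plus $\varepsilon\zeta_{\varepsilon t}(v)\,dt$. Its perturbed curvature is
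$$\mathcal F_{A_v}=\begin{cases}ds\wedge\partial_sv+dt\wedge(\partial_tv-\varepsilon J\nabla H_{\varepsilon t})+\kappa\,ds\wedge dt&\text{on the neck,}\\ ds\wedge b&\text{on the caps.}\end{cases}\tag{3.1}$$
Here $b$ is linear in $\partial_sv$, and $\kappa$ is bilinear in $\partial_sv$ and $(\partial_tv,\varepsilon)$, with coefficients depending smoothly on $v$. Consequently
$$\mathcal E(A_v;U)=2\int_Uv^*\Omega-2\varepsilon\int_{\partial U}H_{\varepsilon t}(v)\,dt.\tag{3.2}$$

A section $\eta$ of $v^*TM$ supported away from $\partial S_T$ defines a self-dual form $\eta^\sharp=ds\wedge\eta-dt\wedge J\eta$, and
$$(\mathcal F_{A_v},\eta^\sharp)=(\partial_sv+J\partial_tv+\varepsilon\nabla H_{\varepsilon t},\,\eta).\tag{3.3}$$
Since $\eta$ is harmonic on each fibre,
$$|d_{A_v}^*(ds\wedge\eta)|+|d_{A_v}^*(dt\wedge\eta)|\le C\big(|\nabla\eta|+(|dv|+\varepsilon)|\eta|\big).\tag{3.4}$$

A strip $u$ gives the collared map $u_T(s,t)=u(\varepsilon s,\varepsilon\beta(t))$. Here $\beta:[0,T]\to[0,T]$ has uniformly bounded derivatives, is the identity on $[2,T-2]$, and equals $0$ on $[0,1]$ and $T$ on $[T-1,T]$. All derivatives of $u_T$ are $O(\varepsilon)$.

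### 3.2 The isomorphism

Let $T_n\to\infty$. We say that connections $A_n$ on $Z_{T_n}$ *converge* to a strip $u$ if, in suitable gauges, $A_n-A_{u_{T_n}}$ lies in $L^2_3$ and its $L^2_3$ norm over $Z(Q)$ tends to zero uniformly in the unit square $Q$.

**Proposition 3.1.** *For each strip $u$ and large $T$ we have $\operatorname{ind}A_{u_T}=\mu(u)$. There are identifications $o_T(u)$ of the orientations of $\det D_u$ with those of the ASD determinant line of $A_{u_T}$. For large $T$, they are continuous on any given compact family of strips and compatible with gluing any given pair of strips that are constant near their ends.*

Together with (G1) and (3.2), this gives
$$\mu(u)=\frac2{\pi^2}\int u^*\Omega+c(x)-c(y),\qquad \mu(u)\in4\mathbb Z\ \text{ if }x=y.\tag{3.5}$$
So the pair $(L,L')$ is monotone, and (S) applies.

**Proposition 3.2.** *Let $T_n\to\infty$, and let $A_n$ be non-constant instantons on $Z_{T_n}$ of index at most one. After translating and passing to a subsequence, they have index one and converge to a Floer strip of index one.*

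**Proposition 3.3.** *Let $u$ be a Floer strip of index one. For large $T$ there is a regular instanton $A(u,T)$ of index one with the following properties.*

(i) *$A(u,T)$ converges to $u$.*

(ii) *If instantons $A_n$ converge to $u$, then for large $n$ the instanton $A_n$ is gauge equivalent to a translate of $A(u,T_n)$.*

(iii) *$o_T(u)$ matches the orientations that translation defines at $u$ and at $A(u,T)$.*

*Proof of Theorem 2.* Choose one representative $u$ of each of the finitely many translation classes of Floer strips of index one. Suppose that $A(u,T)$ is equivalent to a translate of $A(u',T)$ for infinitely many $T$. Comparing holonomies on the fibres shows that $u$ is a uniform limit of translates of $u'$, so $u=u'$. Hence $u\mapsto A(u,T)$ is injective for large $T$. If there were other non-constant instantons of index at most one for arbitrarily large $T$, they would contradict Propositions 3.2 and 3.3(ii). ∎

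*Proof of Theorem 1.* For each $T$, fix coherent orientations on the gauge side. Proposition 3.1, applied to loops of strips, shows that $\det D_u$ is orientable over each homotopy class of strips. There are countably many classes. By a diagonal argument, there is a sequence of values of $T$ along which the orientation transported to each class by $o_T$ is eventually constant. The limiting orientations are coherent because $o_T$ respects gluing.

Take $T$ far along this sequence. The two complexes have the same generators. By Theorem 2 and Proposition 3.3(iii), they have the same differential. By Proposition 3.1, the instanton grading agrees with the Maslov grading on any two generators joined by a strip. Between other generators it defines the relative grading of $\mathrm{SI}_*$, as in [DFL21a]. Now apply (S) and (G2). ∎

*Remark 3.4.* In [DFL21a] orientations are transported through the mixed operator, and here through $o_T$. We have not compared the two recipes sign by sign. For framed Floer homology the group does not depend on the coherent system at all. In that case the fundamental group of the path space is trivial or is generated by a loop of Maslov number 4. So, after changing the signs of some generators, two systems give differentials that differ at most by an overall sign in one degree.

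## 4 Linear analysis

Throughout this section $u$ is a fixed strip and $A=A_{u_T}$. Choose an auxiliary metric on $M$ for which the transverse submanifolds $L$ and $L'$ are totally geodesic. Geodesics, $\exp$ and parallel transport of tangent vectors refer to this metric.

### 4.1 A chart around a lift

Let $\nu$ be a section of $u_T^*TM$ that is collared, with $TL$ and $TL'$ in place of $L$ and $L'$. Transport the universal bundles along the paths $\lambda\mapsto\exp(\lambda\nu)$. The lift of $\exp\nu$ then becomes a connection $A(\nu)$ on the bundle of $A$. Put
$$K\nu=\tfrac{d}{d\lambda}\big|_{\lambda=0}A(\lambda\nu).$$
This 1-form is a contraction of the universal curvature with $\nu$, plus the variation of the $\zeta$ term, so it involves no derivatives of $\nu$. On $\{z\}\times\Sigma$ it is the harmonic form $\nu(z)$.

For $k\in\mathbb Z^2\cap S_T$, let $Q_k=S_T\cap(k+[-\frac34,\frac34]^2)$ and $Z_k=Z(Q_k)$. Let $\{\chi_k\}$ be a subordinate partition of unity made of translates of one product of bump functions. Let $V_k$ be the tangent space at $u_T(k)$ to $L$ or $L'$ if $k$ lies on the corresponding boundary line, and to $M$ otherwise. Extend elements of $V_k$ to collared sections over $Q_k$ by parallel transport along short geodesics.

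For a 1-form $\xi$ on $Z_T$, let $\xi^{\rm har}(z)$ be the harmonic part of $\xi|_{\{z\}\times\Sigma}$. Let $\nu_k\in V_k$ be its best approximation in $L^2(Q_k)$. Define
$$\nu=P\xi=\sum_k\chi_k\nu_k,\qquad a=\xi-K\nu,\qquad\Psi(\xi)=A(\nu)+a,\qquad f(\xi)=\mathcal F_{\Psi(\xi)}.$$
Whenever $\xi$ is given, $\nu$ and $a$ have this meaning. Note that $Pd_A=0$ and that $D\Psi_0$ is the identity. We use the norms
$$[\xi]_k=\|a\|_{L^2_3(Z_k)}+\|\nabla\nu\|_{C^3(Q_k)}+\varepsilon\|\nu\|_{C^0(Q_k)},\qquad|\xi|_k=[\xi]_k+\|\nu\|_{C^0(Q_k)},$$
$$\|\xi\|_T^2=\sum_k[\xi]_k^2,\qquad\|\xi\|_\infty=\sup_k|\xi|_k .$$
Since $P$ is local and smoothing, $(\sum|\xi|_k^2)^{1/2}$ is uniformly equivalent to $\|\xi\|_{L^2_3}$, and $\|\xi\|_\infty$ to $\sup_k\|\xi\|_{L^2_3(Z_k)}$.

Let $\bar\nu(z)$ be the parallel transport of $\nu(Tz)$ from $u_T(Tz)$ to $u(z)$. These points coincide except within distance $2\varepsilon$ of $\partial S$. The section $\bar\nu$ lies in the domain of $D_u$, and $\|\bar\nu\|_{L^2_1}\le C\|\xi\|_T$. We also have
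$$\|\nu\|_{L^p}\le C\varepsilon^{-2/p}\|\bar\nu\|_{L^p},\qquad \|\nu\|_{C^0(Q_k)}\le C(\|\nu\|_{L^p(Q_k)}+[\xi]_k).$$
Taking $p=2$, and then $p=8$ with the embedding $L^2_1(S)\subset L^8(S)$, gives
$$\varepsilon\|\xi\|_{L^2_3}\le C(\|\bar\nu\|+\varepsilon\|\xi\|_T),\qquad\|\xi\|_\infty\le C\varepsilon^{-1/4}\|\xi\|_T.\tag{4.1}$$

The purpose of the chart is that every term in the next estimate contains a factor $[\cdot]_k$.

**Lemma 4.1.** *If $\|\xi\|_\infty\le1$, then*
$$\|D^2f_\xi(\xi_1,\xi_2)\|_{L^2_2(Z_k)}\le C\big(|\xi_1|_k[\xi_2]_k+[\xi_1]_k|\xi_2|_k+[\xi]_k|\xi_1|_k|\xi_2|_k\big).$$

*Proof.* We have
$$f(\xi)=\mathcal F_{A(\nu)}+d_{A(\nu)}a+\tfrac12[a\wedge a]+*_3\big(\nabla h_T(A(\nu)+a)-\nabla h_T(A(\nu))\big).$$
Both $A(\nu)-A$ and, by (3.1), $\mathcal F_{A(\nu)}$ are pointwise functions of $\nu$, $\nabla\nu$, $du_T$ and $\varepsilon$. Regard these as independent variables. On $Z_k$ we then have
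$$f(\xi)=\Phi(\nu;\,a,\nabla\nu,du_T,\varepsilon).$$
The map $\Phi$ is smooth into $L^2_2$ when $a$ is measured in $L^2_3$ and the other arguments in $C^3$, and its derivatives are uniformly bounded on bounded sets. By (3.1), it vanishes when its last four arguments do. So its second derivative in the first argument is $O([\xi]_k+\varepsilon)$. Every other term of $D^2f$ contains a variation of $a$ or of $\nabla\nu$. ∎

### 4.2 The basic estimate

We impose the Coulomb condition on the remainder only, and put
$$\mathcal D\xi=(d_A^*a,\ d_A^{h,+}\xi).$$
The operators $(d_A^*(1-\lambda KP),d_A^{h,+}):L^2_3\to L^2_2$, for $0\le\lambda\le1$, join the ASD operator to $\mathcal D$. They are all Fredholm. Indeed, $Pd_A=0$, and $d_A^{h,+}d_A=[\mathcal F_A^+,\cdot\,]$ is compact. So on $\operatorname{im}d_A\oplus\ker d_A^*$ they are triangular modulo compact operators, with diagonal independent of $\lambda$. We use this path to identify indices and orientations.

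**Lemma 4.2.** *For large $T$ we have $\|\xi\|_T\le C(\|\mathcal D\xi\|_{L^2_2}+\|\bar\nu\|)$.*

*Proof.* We may assume that $\xi$ is smooth and compactly supported.

*Step 1: a Poincaré inequality.* Put $e_k=\|d_A^h\xi\|_{L^2(Z_k)}+\varepsilon|\xi|_k$ and $e^2=\sum e_k^2$. We claim that
$$\|\xi\|_T\le C(\|\mathcal D\xi\|_{L^2_2}+e).\tag{4.2}$$

The set $Z_k$ is the product of an $s$-interval with a manifold $N$ as in Lemma 2.1. After parallel transport to $u_T(k)$, we have $A=B+O(\varepsilon)$ on $Z_k$, where $B$ is pulled back from a solution on $N$. So $\|d_B^h\xi\|_{L^2(Z_k)}\le Ce_k$. Choose a slice $\{s_0\}\times N$ on which the same bound holds.

Subtracting $d_B\int_{s_0}^s\xi(\partial_s)$ from $\xi$ leaves a path $b(s)$ of 1-forms on $N$ with $\partial_sb=\iota_{\partial_s}d_B^h\xi$. Thus $b=b(s_0)+O(e_k)$ in $L^2$. Applying Lemma 2.1(ii) to $b(s_0)$ gives $\nu_k'\in V_k$ and a 0-form $\phi_k$ with
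$$\xi=K\nu_k'+d_A\phi_k+O(e_k)\quad\text{in }L^2(Z_k).$$
Here we have returned from $B$ to $A$. This costs $O(e_k)$, because taking harmonic parts and using Lemma 2.1(i) gives $|\nu_k'|+\|\phi_k\|\le C(|\xi|_k+e_k)$.

It follows that $\xi^{\rm har}=\nu_k'+O(e_k)$ in $L^2(Q_k)$, so we may replace $\nu_k'$ by $\nu_k$. Hence $\nu_k-\nu_l=O(e_k+e_l)$ on $Q_k\cap Q_l$. This holds in $C^4$, because the derivatives of $\nu_k$ are $O(\varepsilon|\nu_k|)$. Therefore
$$\sum_k\|\nabla\nu\|^2_{C^3(Q_k)}+\sum_k\|a-d_A\phi_k\|^2_{L^2(Z_k)}\le Ce^2 .$$
Lemma 2.1(i), applied on fibres, bounds $\phi_k-\phi_l$ by $d_A(\phi_k-\phi_l)$ on overlaps. So $\phi=\sum\chi_k\phi_k$ satisfies $\|a-d_A\phi\|\le Ce$, and then $\|\phi\|\le C(\|a\|+e)$. From
$$\|a\|^2=(d_A^*a,\phi)+(a,a-d_A\phi)$$
we obtain $\|a\|\le C(\|d_A^*a\|+e)$. Differentiating (3.1) shows that $\|d_A^hK\nu\|_{L^2_2}\le Ce$. The local elliptic estimate for the ASD operator, applied to $a$, now proves (4.2).

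*Step 2: the energy identity.* By (2.2), $\mathcal E(\Psi(\lambda\xi))$ is independent of $\lambda$. Its second derivative at $\lambda=0$ gives
$$\|d_A^h\xi\|^2=2\|d_A^{h,+}\xi\|^2+\int_{Z_T}\langle\mathcal F_A\wedge D^2f_0(\xi,\xi)\rangle .$$
Since $\mathcal F_A=O(\varepsilon)$, Lemma 4.1 bounds the integral by $C\varepsilon\|\xi\|_{L^2_3}\|\xi\|_T$. Inserting this in (4.2) and absorbing $\|\xi\|_T$ gives
$$\|\xi\|_T\le C(\|\mathcal D\xi\|_{L^2_2}+\varepsilon\|\xi\|_{L^2_3}).$$
The first inequality in (4.1) finishes the proof. ∎

### 4.3 Comparison of the two operators

Choose a finite-dimensional space $W$ of smooth sections of $u^*TM$, compactly supported in the interior of $S$, such that $\widehat D(\bar\nu,w)=D_u\bar\nu+w$ is onto. For a section $\eta$ over $S$, put $\eta_T(z)=\chi(t)\eta(\varepsilon z)$. Here the cutoff $\chi$ vanishes outside $[2,T-2]$ and equals 1 on $[3,T-3]$. Define
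$$\widehat{\mathcal D}(\xi,w)=\mathcal D\xi+(0,\tfrac\varepsilon2w_T^\sharp),$$
and let $\Theta(\xi,w)$ be the $L^2$-orthogonal projection of $(\bar\nu,w)$ to $\ker\widehat D$.

**Lemma 4.3.** *For large $T$ we have $\operatorname{ind}A=\mu(u)$, the map $(\widehat{\mathcal D},\Theta)$ is an isomorphism, and*
$$\|(\bar\nu,w)-\Theta(\xi,w)\|\le C\big(\|\widehat{\mathcal D}(\xi,w)\|+\varepsilon^{1/2}\|\xi\|_T\big),\tag{4.3}$$
$$\|\xi\|_T+\|w\|\le C\big(\|\widehat{\mathcal D}(\xi,w)\|_{L^2_2}+\|\Theta(\xi,w)\|\big).\tag{4.4}$$

*Proof.* Let $\eta\in L^2_1(S)$. Its $L^2$ norm within distance $3\varepsilon$ of $\partial S$ is at most $C\varepsilon^{1/2}\|\eta\|_{L^2_1}$. Hence $\|\nabla\eta_T\|\le C\varepsilon^{-1/2}\|\eta\|_{L^2_1}$. Integration by parts and (3.4) give
$$\varepsilon\,|(d_A^ha,\eta_T^\sharp)|\le C\varepsilon^{1/2}\|\xi\|_T\|\eta\|_{L^2_1}.$$
On harmonic forms, the universal covariant derivative followed by harmonic projection is the Levi-Civita connection of the Kähler metric. So differentiating (3.1), pairing as in (3.3) and rescaling gives
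$$\varepsilon(d_A^hK\nu,\eta_T^\sharp)=(D_u\bar\nu,\chi(Tt)\eta).$$
Also $\frac{\varepsilon^2}2(w_T^\sharp,\eta_T^\sharp)=(w,\eta)$ and $\|\varepsilon\eta_T^\sharp\|\le C\|\eta\|$. Removing the factor $\chi(Tt)$ costs another $C\varepsilon^{1/2}\|\xi\|_T\|\eta\|_{L^2_1}$. Altogether,
$$|(\widehat D(\bar\nu,w),\eta)|\le C\big(\|\widehat{\mathcal D}(\xi,w)\|+\varepsilon^{1/2}\|\xi\|_T\big)\|\eta\|_{L^2_1}.$$
The element $r=(\bar\nu,w)-\Theta(\xi,w)$ is orthogonal to $\ker\widehat D$. So $r=\widehat D^*\eta$ for some $\eta$ with $\|\eta\|_{L^2_1}\le C\|r\|$. For this $\eta$ the left side above is $\|r\|^2$, which proves (4.3). Combining (4.3) with Lemma 4.2 gives (4.4).

In particular $\Theta$ is injective on $\ker\widehat{\mathcal D}$, so
$$\operatorname{ind}A+\dim W\le\dim\ker\widehat{\mathcal D}\le\dim\ker\widehat D=\mu(u)+\dim W .$$
Both indices are spectral flows, and both change sign when $u(s,t)$ is replaced by $u(-s,t)$. The same inequality for the reversed strip therefore forces equality throughout. Hence $\widehat{\mathcal D}$ is onto, and $\Theta$ maps its kernel isomorphically to $\ker\widehat D$. ∎

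*Proof of Proposition 3.1.* The two determinant lines are $\det\ker\widehat D\otimes\det W^*$ and $\det\ker\widehat{\mathcal D}\otimes\det W^*$. Let $o_T(u)$ be induced by $\Theta$.

If $W\subset W'$, then on both sides the larger kernel is an extension of $W'/W$ by the smaller one. By (4.3) and (4.4), the maps $\Theta$ respect these extensions up to $O(\varepsilon^{1/2})$, and their inverses are uniformly bounded. So any two choices of $W$ give the same $o_T(u)$ for large $T$.

The constants in Lemma 4.3 depend only on bounds for the derivatives of $u$, for a right inverse of $\widehat D$, and for the elements of $W$ and the distance of their supports from $\partial S$. They are therefore locally uniform in $u$, which gives continuity on compact families.

Finally, glue two strips that are constant near their ends, using an integer length $R$ and the sum of their spaces $W$. The same bounds hold uniformly for large $R$. Fix a large $T$ and let $R\to\infty$. On both sides, the gluing isomorphism cuts off translated kernel elements, adds them, and makes a correction that tends to zero. Since $P$ is local and commutes with integer translations, $\Theta$ for the glued strip tends to the direct sum of the two maps $\Theta$. So $o_T$ respects gluing. ∎

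## 5 Non-linear analysis

### 5.1 Instantons with small curvature

Let $\mathbb D_r(z)$ be the ball of radius $r$ about $z$ in $S_T$. For an instanton $A$ on $Z_T$ put
$$\rho(z)=\varepsilon+\mathcal E(A;\mathbb D_3(z))^{1/2}.$$

**Lemma 5.1.** *There is $\rho_0>0$, independent of $A$ and $T$, with the following property. Over $\{\rho<\rho_0\}$ there are a collared map $v$ and a gauge in which $A=A_v+a$, such that $dv$, $a$ and their first three derivatives are $O(\rho(z))$ over $z$. Near each end of $S_T$, the map $v$ equals the limit of $A$ and $a$ lies in $L^2_3$.*

*Proof.* Suppose that $Q_k$ meets $\{\rho<\rho_0\}$. Let $\rho_k$ be $\varepsilon$ plus the $L^2$ norm of $\mathcal F_A$ over the larger square $k+[-\frac78,\frac78]^2$. Then $\rho_k\le\rho$ on $Q_k$.

Since $\nabla h_T$ is bounded, a small $\rho_0$ prevents concentration of $F_A$. By Uhlenbeck compactness and elliptic regularity [DK90, §4.4], near $Z_k$ and up to gauge, $A$ is then as close as we wish in any fixed $C^m$ to the pullback of a solution on $N$. The form $\iota_{\partial_s}\mathcal F_A$ determines $\mathcal F_A$ and lies in the kernel of the ASD operator. So $\mathcal F_A=O(\rho_k)$ in $C^m(Z_k)$.

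Apply Lemma 2.1(iii) on one slice, and integrate $\partial_sB=\iota_{\partial_s}\mathcal F_A$ in temporal gauge. This gives a point $p_k\in M$ and a bundle identification $g_k$ under which
$$A=A_{p_k}+O(\rho_k)\quad\text{in }C^4(Z_k).$$
The point $p_k$ lies in $L$ or $L'$ when $k$ is on the corresponding boundary line. Far out on an end, where $A$ converges exponentially, take $p_k$ to be its limit and $g_k$ to be one common asymptotic gauge.

If $z\in Q_k\cap Q_l$, comparing traces of holonomies gives $\operatorname{dist}(p_k,p_l)\le C\rho(z)$. Let $v(z)$ be the Riemannian centre of mass of the points $p_k$ with weights $\chi_k(z)$. The map $v$ is collared because $L$ and $L'$ are totally geodesic, and its derivatives are $O(\rho)$. After parallel transport from $p_k$ to $v$, each $g_k$ identifies $A$ with $A_v+O(\rho)$.

Hence $g_l^{-1}g_k$ has covariant derivative $O(\rho)$. Lift it to SU(2) on a fibre and apply Lemma 2.1(i) to its trace-free part. This gives $g_l^{-1}g_k=1+O(\rho)$ in $C^4$. The orthogonal factor in the polar decomposition of $\sum\chi_kg_k$ is the required gauge. ∎

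### 5.2 Decay of energy

Put $\Lambda(z,r)=\varepsilon^2r^2+\mathcal E(A;\mathbb D_r(z))$.

**Lemma 5.2.** *There are $\hbar,\gamma\in(0,1)$ such that, for any instanton with $\Lambda(z,R)\le\hbar$,*
$$\Lambda(z,r)\le C(r/R)^{2\gamma}\Lambda(z,R)\qquad\text{for }1\le r\le R .$$

*Proof.* We use Widman's hole-filling argument [Wid71]. Suppose that $r\ge20$, that $\Lambda(z,2r)\le\hbar$, and that $\mathbb D_{2r}(z)$ is either a full disc or a half-disc centred on $\partial S_T$. Put $\Delta=\Lambda(z,2r)-\Lambda(z,r)$, so that $\Delta\ge3\varepsilon^2r^2$.

It suffices to prove $\Lambda(z,r)\le C\Delta$. This gives $\Lambda(z,r)\le\frac C{C+1}\Lambda(z,2r)$. For a general centre, one iterates this until the discs reach the boundary, and then iterates about the nearest boundary point.

For small $\hbar$, Lemma 5.1 applies on $\mathbb D_{2r-3}(z)$. Between the radii $r+3$ and $2r-3$, both $\sup\rho^2$ and $\int\rho^2$ are at most $C\Delta$. So some circle or semicircle $\Gamma$ in this range satisfies $\int_\Gamma\rho^2\le C\Delta/r$. The length $\ell$ of $v(\Gamma)$ then satisfies $\ell^2\le C\Delta$.

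Let $U$ be the region enclosed by $\Gamma$. By (2.2), $\mathcal E(A;U)=\mathcal E(A_v;U)+O(\Delta)$. The last term of (3.2) vanishes for a constant map, so it is $O(\varepsilon r\ell)=O(\Delta)$. Thus
$$\mathcal E(A;U)=2\int_Uv^*\Omega+O(\Delta).$$

Cone off $v(\Gamma)$ by geodesics from one of its points, chosen to be an endpoint if $\Gamma$ is a semicircle. The cone has area $O(\ell^2)$. Together with $v|_U$ it forms a sphere, or a disc with boundary on one Lagrangian, say $L$, whose symplectic area is $O(\hbar)$.

The universal bundles pull back to a bundle on the closed manifold $S^2\times\Sigma$ or $(D^2\times\Sigma)\cup(S^1\times Y)$. By the computation behind (3.2) and Chern–Weil theory, the symplectic area is $-\pi^2$ times the Pontryagin number of this bundle. It therefore vanishes when $\hbar$ is small. So $\int_Uv^*\Omega=O(\ell^2)$, and $\Lambda(z,r)\le C\Delta$. ∎

### 5.3 Compactness

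*Proof of Proposition 3.2.* By (G1) we may assume that all $A_n$ have the same limits $x,y$, the same index and the same energy $\mathcal E$. Let $\mathfrak m_n$ be the measure $|\mathcal F_{A_n}|^2d\mathrm{vol}$, pushed forward to $S_{T_n}$ and rescaled to $S$. Let $v_n$ and $a_n$ be given by Lemma 5.1, and put $\bar v_n(z)=v_n(T_nz)$.

*Step 1: local limits.* Apply any translations, and pass to a subsequence on which $\mathfrak m_n$ converges weakly on compact sets to a measure $\mathfrak m$. Let $\mathcal S$ be the finite set of its atoms of mass at least $\hbar/2$. We claim that a subsequence of $\bar v_n$ converges, locally uniformly off $\mathcal S$, to a Floer strip $u$ with
$$2|\partial_su|^2\,ds\,dt\le\mathfrak m.\tag{5.1}$$

Near a point outside $\mathcal S$, Lemma 5.2 applies with $R$ a fixed multiple of $T_n$. There $\rho\le C\varepsilon_n^\gamma$, so $\bar v_n$ is defined. Since $|dv_n|\le C\rho$, the Dirichlet integral of $\bar v_n$ over any small ball of radius $r$ is at most $Cr^{2\gamma}$. By Morrey's lemma the maps $\bar v_n$ are equicontinuous up to the boundary. A subsequence converges, locally uniformly and weakly in $L^2_{1,\rm loc}$, to a map $u$ on $S\setminus\mathcal S$ with boundary values in $L$ and $L'$.

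Let $X(z,\cdot)$ be a smooth family of vector fields on $M$, compactly supported in the interior of $S\setminus\mathcal S$. Put $\eta(z)=X(\varepsilon_nz,v_n(z))$, so that $\nabla\eta=O(\rho)$. Let $\omega$ be $\eta^\sharp$ or $ds\wedge\eta$. By (3.4),
$$(\mathcal F_{A_n}-\mathcal F_{A_{v_n}},\omega)=(a_n,d^*_{A_{v_n}}\omega)+O\Big(\int_{\operatorname{supp}\eta}\rho^2\Big)=O(1).$$
Multiply by $\varepsilon_n$ and let $n\to\infty$. For $\omega=\eta^\sharp$, (3.3) shows that $u$ is a weak solution of (2.1). For $\omega=ds\wedge\eta$, the identity $|\mathcal F_{A_n}|^2=2|\iota_{\partial_s}\mathcal F_{A_n}|^2$ gives
$$2(\partial_su,X(u))^2\le\mathfrak m(\operatorname{supp}X)\,\|X(u)\|^2,$$
which implies (5.1).

A continuous $L^2_1$ solution is smooth. Indeed, in a small chart straightening the Lagrangian, $J(u)$ is uniformly close to a constant. The Calderón–Zygmund inequality then gives $u\in L^p_1$ with $p>2$, and [MS12, Theorem B.4.1] applies. By (5.1) the energy is finite, so the singularities at $\mathcal S$ are removable [MS12, Theorem 4.1.2]. This proves the claim.

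*Step 2: no energy is lost.* For each small $\delta>0$ there is $\delta'>0$ such that the following holds for large $n$:

$(*)$ If $\mathfrak m_n([s-1,s+1]\times[0,1])<\delta'$, then $\bar v_n(s,\cdot)$ is defined and lies within distance $\delta$ of a point of $L\cap L'$.

Otherwise Step 1 would produce a chord of $H$ that is not one of the constant chords.

The values of $s$ violating the hypothesis of $(*)$ are covered by a bounded number of unit intervals. After passing to a subsequence, they stay within bounded distance of points $s_n^1<\dots<s_n^j$ whose mutual distances diverge. Step 1, centred at these points, gives Floer strips $u^1,\dots,u^j$. By $(*)$ they form a chain from $x$ to $y$. By (5.1), $\sum2\int(u^i)^*\Omega\le\mathcal E$. So (3.5) and (G1) give
$$\sum_i\mu(u^i)\le\operatorname{ind}A_n\le1,$$
with equality on the left exactly when no energy is lost.

If no $u^i$ were non-constant, then $x=y$, and $\operatorname{ind}A_n=\pi^{-2}\mathcal E$ would be a positive multiple of 4. Non-constant Floer strips have positive index by Lemma 2.2. So exactly one of the strips, $u$, is non-constant. Moreover $\mu(u)=\operatorname{ind}A_n=1$ and $2\|\partial_su\|^2=\mathcal E$.

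Centre the sequence at $u$. Then (5.1) is an equality, $\mathcal S$ is empty, and the measures $\mathfrak m_n$ have uniformly small tails. Lemma 5.2 gives $\sup\rho\to0$, and $(*)$ gives $\bar v_n\to u$ uniformly on $S$. By Lemma 5.1, $a_n\to0$ in $C^3$, and $v_n=\exp_{u_{T_n}}\nu_n$ for exponentially decaying collared sections $\nu_n$ that tend to zero in $C^4$. Hence $A_n=A(\nu_n)+a_n$ converges to $u$. ∎

### 5.4 Existence and uniqueness

Let $u$ be a Floer strip of index one. We return to the notation of Section 4, with $A=A_{u_T}$ and $W=0$. Thus $\Theta$ takes values in $\ker D_u=\mathbb R\,\partial_su$.

**Lemma 5.3.** *There is $\delta>0$ such that, for large $T$, the equations*
$$d_A^*a=0,\qquad f(\xi)^+=0,\qquad\Theta\xi=0\tag{5.2}$$
*have exactly one solution $\xi\in L^2_3$ with $\|\xi\|_\infty\le\delta$. It satisfies $\|\xi\|_T\le C\varepsilon^{1/2}$. The linearization of (5.2) is invertible along the segment from $0$ to $\xi$.*

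*Proof.* By (3.1), $\mathcal F_A^+$ and its derivatives are $O(\varepsilon^2e^{-c\varepsilon|s|})$ for $2\le t\le T-2$, and $O(\varepsilon e^{-c\varepsilon|s|})$ elsewhere, for some $c>0$. So $\|\mathcal F_A^+\|_{L^2_2}\le C\varepsilon^{1/2}$.

Put $\mathcal N(\xi)=f(\xi)-\mathcal F_A-d_A^h\xi$. For $\|\xi\|_\infty\le1$, Lemma 4.1 and (4.1) give
$$\|\mathcal N(\xi)\|_{L^2_2}\le C\|\xi\|_\infty\|\xi\|_T,\qquad\|D\mathcal N_\xi(\xi_1)\|_{L^2_2}\le C\varepsilon^{-1/4}\|\xi\|_T\|\xi_1\|_T .$$
On the ball $\|\xi\|_T\le\varepsilon^{1/3}$, both $\|\xi\|_\infty$ and $\|D\mathcal N_\xi\|$ are $O(\varepsilon^{1/12})$. By Lemma 4.3, the linearization is invertible on this ball, and the contraction principle gives exactly one solution in it.

Now let $\xi$ be any solution with $\|\xi\|_\infty\le\delta$. By (4.4) and the first inequality above,
$$\|\xi\|_T\le C\varepsilon^{1/2}+C\delta\|\xi\|_T.$$
For small $\delta$ this gives $\|\xi\|_T\le C\varepsilon^{1/2}$, so $\xi$ lies in the ball. ∎

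**Lemma 5.4.** *Let $\xi'\in L^2_3$, with $\|\xi'\|_\infty$ smaller than a constant independent of $T$. Then $A+\xi'$ is gauge equivalent to $\Psi(\xi)$, where $\xi\in L^2_3$ depends smoothly on $\xi'$ and*
$$d_A^*a=0,\qquad\|\xi\|_\infty\le C\|\xi'\|_\infty,\qquad\|P\xi-P\xi'\|_{C^0}\le C\|\xi'\|_\infty^2 .$$

*Proof.* Consider the map
$$L^2_4\times L^2_3\to L^2_3\times L^2_2,\qquad(\phi,\xi)\mapsto\big((e^\phi)^*\Psi(\xi)-A,\ d_A^*a\big).$$
Give each space the norm $\sup_k\|\cdot\|_{L^2_m(Z_k)}+\lambda\|\cdot\|_{L^2_m}$, where $0<\lambda\le1$. The map is local, so its second derivative is bounded near the origin uniformly in $T$ and $\lambda$.

Its derivative at the origin is $(\xi+d_A\phi,\,d_A^*a)$. Since $Pd_A=0$, inverting it amounts to inverting $d_A^*d_A$. By Lemma 2.1(i), this operator has a uniform spectral gap. The gap survives conjugation by the weights $e^{-c|z-k|}$ for small $c$, so the inverse is bounded in our norms, uniformly in $T$ and $\lambda$.

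Choose $\lambda$ with $\lambda\|\xi'\|_{L^2_3}\le\|\xi'\|_\infty$ and apply the inverse function theorem. The small solution is unique in the supremum norm alone, so it does not depend on $\lambda$. For the last estimate, apply $P$ to $\xi'=\xi+d_A\phi+O(\|\xi'\|^2_\infty)$. ∎

*Proof of Proposition 3.3.* Put $A(u,T)=\Psi(\xi)$, with $\xi$ from Lemma 5.3. It has index one by Proposition 3.1, and it is regular because the linearization of (5.2) is onto. By (4.1), $\|\xi\|_\infty\le C\varepsilon^{1/4}$, which gives (i).

For (ii), let $A_n$ converge to $u$. Its translate by $\sigma T_n$ is within $o(1)$ of the lift of $u(\cdot+\sigma,\cdot)$. Regard $\partial_su$ as a collared section along $u_{T_n}$. For small $\sigma$ the translate is $A+\xi'$, where $\xi'\in L^2_3$ is continuous in $\sigma$ and
$$\xi'=\sigma K(\partial_su)+O(\sigma^2)+o(1)\quad\text{in }\|\cdot\|_\infty .$$
Let $\xi^\sigma$ be given by Lemma 5.4. Since $PK(\partial_su)=\partial_su+O(\varepsilon)$ and $\partial_su$ is integrable on $S$,
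$$\theta(\sigma):=(\Theta\xi^\sigma,\partial_su)=\sigma\|\partial_su\|^2+O(\sigma^2)+o(1).$$
Fix a small $\sigma_0>0$. For large $n$ we have $\theta(-\sigma_0)<0<\theta(\sigma_0)$, and $\|\xi^\sigma\|_\infty\le\delta$ for $|\sigma|\le\sigma_0$. At a zero of $\theta$, the form $\xi^\sigma$ solves (5.2), so it equals $\xi$. This proves (ii).

For (iii), apply the same construction to $A(u,T)$ itself. Then $\xi^0=\xi$, and $\xi^\sigma$ is differentiable in $\sigma$ by elliptic regularity. Translation acts freely, so $\theta$ vanishes only at $0$. Also $\theta'(0)\ne0$, because the linearization of (5.2) is invertible. Hence $\theta'(0)>0$. In other words, $\Theta$ sends the generator of translations to a positive multiple of $\partial_su$.

Along the segment from $0$ to $\xi$, the linearization of the first two equations in (5.2) is onto, and $\Theta$ is an isomorphism on its kernel. So the generator of translations has the orientation that $o_T(u)$ assigns to $\partial_su$.

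Our choice of gauge condition does not affect this conclusion. At $A(u,T)$, every convex combination of our condition with the Coulomb condition acts on infinitesimal gauge transformations as $d_A^*d_A+O(\|\xi\|_\infty)$. Each therefore defines a slice, and the kernels are identified throughout with the tangent line of the moduli space. ∎

## 6 Perturbations

It remains to choose $H$. The argument adapts that of Floer, Hofer and Salamon [FHS95], with $J$ held fixed.

*Proof of Lemma 2.2.* Take a separable Banach space of smooth Hamiltonians that vanish as required, containing a dense subset of $C_c^\infty\big((0,1)\times(M\setminus(L\cap L'))\big)$. Since $L$ and $L'$ are transverse, a small element $H$ has only the constant chords, and the constant strips are regular.

By the Sard–Smale theorem, it suffices to rule out a non-constant Floer strip $u$ and a non-zero $\eta\in\ker D_u^*$ such that
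$$\int_Sd\dot H_t(\eta)=0$$
for all variations $\dot H$.

Consider the interior points $(s,t)$ at which $\partial_su\ne0$ and $u(s,t)$ lies neither in $L\cap L'$ nor in $u((\mathbb R\setminus\{s\})\times\{t\})$. They form an open dense set, by [FHS95, Theorem 4.3]; see [Sch16, §6] for strips. Near such a point, the map $(s,t)\mapsto(t,u(s,t))$ is an embedding and stays away from the rest of its image.

Variations that vanish on this embedded piece show that $\eta=g\,\partial_su$ there, for a function $g$. Arbitrary variations supported near it then show that $\partial_sg=0$. Since $D_u\partial_su=0$,
$$0=D_u^*\eta=-2g\nabla_s\partial_su+(\partial_tg)\,J\partial_su .$$
Pairing with $\partial_su$ gives $g\,\partial_s|\partial_su|^2=0$. By unique continuation, $\eta$ is non-zero on a dense set. So $|\partial_su|$ is independent of $s$ on all of $S$, which is impossible for a non-constant Floer strip. ∎
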